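\documentclass[a4paper,10pt]{article}
\usepackage{amsthm,amssymb,amsmath,times}
\newtheorem{Def}{Definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cx}{\preccurlyeq}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{\textbf{Capacity Region of the Gaussian Z-Interference Channel\\ at High SNR and Above an Explicit Threshold}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the capacity region of the weak Gaussian Z-interference channel to within $O(1/\mathrm{INR})$ nats, uniformly in the other parameters. We determine it exactly when the SINR at the interfered receiver exceeds an explicit threshold, which is always below $3.93$ and tends to zero with the cross gain. Gaussian superposition coding with power control achieves both results. The converse rests on a sharp entropy inequality that holds for all powers, noise variances and dimensions, and whose extremizers time-share between two Gaussian inputs. The exact region at finite power below the threshold remains open.
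\end{abstract}

\textbf{Keywords:} Z-interference channel, Han--Kobayashi region, power control, extremal entropy inequality, convex order, localization, heat flow.

\section{Introduction}
We consider two senders and two receivers, with outputs $X_1+Z$ and $gX_1+X_2+Z'$. The noises are standard Gaussian, and the inputs have powers $\mathrm{SNR}_1$ and $\mathrm{SNR}_2$. Each receiver wants the message of its own sender. We write $\mathrm{INR}=g^2\,\mathrm{SNR}_1$. The capacity region is known for $g\ge1$ \cite{HK,Sato81}. For $0<g<1$ it has been open since the work of Sato \cite{Sato78} and Costa \cite{Costa85}.

The two corner points are known. One of them maximizes the sum rate \cite{Sato78,Costa85}. The other was conjectured by Costa and established by Polyanskiy and Wu \cite{PW}. Between them, the Han--Kobayashi scheme \cite{HK} is within half a bit of capacity \cite{ETW}, and the outer bounds of \cite{GN,GNN} limit the slope at Costa's corner. To our knowledge, no boundary point strictly between the corners has been identified for any $0<g<1$. Costa \cite{Costa11} found that Gaussian signaling benefits from power control. His \emph{noiseberg} region is the best that Gaussian Han--Kobayashi coding can do \cite{CGNN}, and it is the natural candidate for the capacity region. The analogous statement for two-sided interference was recently disproved \cite{Two}.

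Costa, Nair, Ng and Wang \cite{CNNW} reduced the problem to a conjecture that Gaussian inputs maximize
\begin{equation}\label{eq:CNNW}
\beta\,h(X_1+X_2+Z_1+Z_2)+h(X_1+Z_1)-(1+\beta)\,h(X_1+Z_1+Z_2),
\end{equation}
less a quadratic cost on $X_1$, under a covariance constraint on $X_2$. Liu \cite{Liu} disproved this conjecture, even with no cost on $X_1$. He also showed that the Gaussian inputs selected by power control are locally stable. Their global optimality was left open.

Here we prove that, with no cost on $X_1$ and an average power constraint on $X_2$, Gaussian inputs with power control maximize (\ref{eq:CNNW}) globally. This holds for all parameters and in every dimension. It gives the high-SNR capacity region for every cross gain and every $\mathrm{SNR}_2$, including the part that requires time sharing. It also gives the exact region above a threshold. We do not prove that the noiseberg region is exactly optimal for all parameters.

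Notation is fixed in Section \ref{sec:not}. Section \ref{sec:main} states the results, and Section \ref{sec:over} sketches the converse. Sections \ref{sec:cx} through \ref{sec:thm1} prove the entropy inequality, and Section \ref{sec:cap} applies it to the channel.

\section{Notation}\label{sec:not}
Logarithms are natural. All random vectors are taken to have finite second moments, and $G$ is a standard Gaussian vector independent of everything else. We write $\ip{X}{X'}=E[X\cdot X']$ and $\|X\|^2=\ip XX$. The Laplacian is $\Delta$. The \emph{convex order} $W\cx Y$ means that $E\chi(W)\le E\chi(Y)$ for all convex $\chi$. By Strassen's theorem \cite{Str}, this holds if and only if $W$ and $Y$ have a coupling with $E[Y|W]=W$. We put $v(W,Y)=\|Y\|^2-\|W\|^2$.

For $L>0$, let $\mathcal U_L$ be the set of functions $U:\R^n\to\R$ such that $\int e^{-U}=1$ and $|x|^2/2L-U(x)$ is convex. The density of $X+\sqrt L\,G$ is $e^{-V}$ with $V$ smooth and in $\mathcal U_L$. For $y>0$ define
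\[
\ell(y)=\frac{\log(1+y)}{y},\qquad \kappa(y)=(1+y)\ell(y)-1,\qquad \psi(y)=\tfrac12(y-1-\log y).
\]
The function $\ell$ decreases from $1$ to $0$, and $\kappa$ increases from $0$ to $\infty$. The root of $\kappa(x)=1$ is $x_0=3.92\ldots$.

\section{Problem Formulation and Main Results}\label{sec:main}
The capacity region depends only on the marginal channels. After scaling the second output we may therefore use the degraded form \cite{Costa85}
\[
Y_1=X_1+Z_1,\qquad Y_2=X_1+X_2+Z_1+Z_2 .
\]
The noises are independent and white with variances $N_1=1$ and $N_2=g^{-2}-1$. The powers are $P_1=\mathrm{SNR}_1$ and $P_2=\mathrm{SNR}_2/g^2$. Our proofs allow any $N_1,N_2,P_1,P_2>0$.

\begin{Def}
A pair $(R_1,R_2)$ is \emph{achievable} if there are block codes for two independent uniform messages with these rates, with $\|X_i\|^2\le nP_i$ at block length $n$, whose average error probabilities tend to zero. The \emph{capacity region} $\mathcal C$ is the closure of the set of achievable pairs.
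\end{Def}

\subsection{The Entropy Inequality}
For independent $X_1,X_2$ in $\R^n$, let
\[
A=X_1+Z_1,\qquad W=A+Z_2,\qquad Y_2=W+X_2 .
\]
Suppose that $A$ and $X_2$ are white Gaussian with variances $a$ and $p$. Then $h(Y_2)-h(W)=n\,r(p,a)$ and $h(W)-h(A)=n\,c(a)$, where
\[
r(p,a)=\tfrac12\log\Bigl(1+\frac p{a+N_2}\Bigr),\qquad c(a)=\tfrac12\log\Bigl(1+\frac{N_2}a\Bigr).
\]
For every $X_1$, data processing gives $h(W)-h(A)=I(Z_2;W)\le n\,c(N_1)$. Define
\[
m(p,a)=\frac{\ell(N_2/a)}{\kappa\bigl(p/(a+N_2)\bigr)} .
\]

Let $P>0$ and $0<c\le c(N_1)$. For $\theta\in[c/c(N_1),1]$, define $p_\theta$ and $a_\theta\ge N_1$ by $\theta p_\theta=P$ and $\theta c(a_\theta)=c$. The quantity $m(p_\theta,a_\theta)$ is continuous and strictly increasing in $\theta$. Let $\theta^*$ be the largest $\theta$ for which it is at most one, or the left endpoint if there is no such $\theta$. With $(p^*,a^*)=(p_{\theta^*},a_{\theta^*})$, set
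\[
\Gamma(P,c)=\theta^*\,r(p^*,a^*).
\]
Then $\Gamma$ is continuous. Since $\log(1+x)\le\sqrt x$ and $c(a)\ge N_2/(2a+2N_2)$, we also have $\Gamma(P,c)\le\sqrt{Pc/(2N_2)}$.

\begin{Thm}\label{thm:ineq}
If $\|X_2\|^2\le nP$ and $h(W)-h(A)\le nc$, then
\[
h(Y_2)-h(W)\le n\,\Gamma(P,c).
\]
\end{Thm}

The bound is sharp. Use Gaussian inputs with parameters $(p^*,a^*)$ on a fraction $\theta^*$ of the coordinates, and take $p=0$ and $a\to\infty$ on the others. Since (\ref{eq:CNNW}) equals $\beta[h(Y_2)-h(W)]-[h(W)-h(A)]$, the theorem shows that these inputs attain its supremum per dimension.

\subsection{A Gaussian Achievable Scheme}
We use the following instance of Costa's scheme \cite{Costa11}. Let
\[
T_\theta=P_1+P_2+N_1+\theta N_2,\qquad C=\tfrac12\log(T_1/N_1).
\]

\begin{Lem}\label{lem:ach}
Let $0<\theta\le1$, $a\ge N_1$ and $p=P_2/\theta$, and suppose that $a+N_2+p\le T_\theta$. Then $\mathcal C$ contains the pair given by
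\begin{equation}\label{eq:ach}
R_2=\theta\,r(p,a),\qquad R_1+R_2=\tfrac12\log(T_\theta/N_1)-\theta\,c(a).
\end{equation}
\end{Lem}
\begin{proof}
During a fraction $\theta$ of the time, sender 2 uses power $p$. Sender 1 superposes a private layer of power $a-N_1$ and a common layer of power $T_\theta-a-N_2-p$. Both receivers first decode the common layer, at rate $\frac12\log\frac{T_\theta}{a+N_2+p}$. They then decode their own layers, at rates $\frac12\log(a/N_1)$ and $r(p,a)$. During the remaining time sender 2 is silent and sender 1 uses power $T_\theta-N_1$. The average powers are $P_1$ and $P_2$, and the rates add up to (\ref{eq:ach}).
\end{proof}

Let $\mathcal G$ be the set of nonnegative pairs dominated by a pair (\ref{eq:ach}). Taking $\theta=1$ and $a=N_1+q$ with $0\le q\le P_1$ gives the \emph{superposition points}
\[
R_2(q)=r(P_2,N_1+q),\qquad R_1(q)=C-c(N_1+q)-R_2(q).
\]
Costa's corner is $q=0$, and Sato's corner is $q=P_1$.

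\subsection{Capacity Region}
\begin{Thm}\label{thm:gap}
Suppose that $5N_2<T_0$. If $(R_1,R_2)\in\mathcal C$, then $((R_1-\gamma)^+,R_2)\in\mathcal G$, where
\[
\gamma=-\tfrac12\log\Bigl(1-\frac{5N_2}{T_0}\Bigr)=-\tfrac12\log\Bigl(1-\frac{5(1-g^2)}{g^2+\mathrm{INR}+\mathrm{SNR}_2}\Bigr).
\]
\end{Thm}

For $0<R_2\le R_2(0)$, let $c^*(R_2)$ be the least $c$ with $\Gamma(P_2,c)=R_2$. It exists because $\Gamma(P_2,\cdot)$ passes continuously from $0$ to $R_2(0)$.

\begin{Cor}\label{cor:high}
For all $N_1,N_2,P_2$ and $0<R_2\le R_2(0)$,
\[
\lim_{P_1\to\infty}\Bigl[\tfrac12\log(1+P_1/N_1)-\max\{R_1:(R_1,R_2)\in\mathcal C\}\Bigr]=R_2+c^*(R_2).
\]
\end{Cor}

\begin{Thm}\label{thm:exact}
Suppose that $m(P_2,N_1+P_1)\le1$, that is,
\begin{equation}\label{eq:thr}
\kappa\Bigl(\frac{\mathrm{SNR}_2}{1+\mathrm{INR}}\Bigr)\ge\ell\Bigl(\frac{1-g^2}{g^2+\mathrm{INR}}\Bigr).
\end{equation}
Then $\mathcal C$ is the set of nonnegative pairs dominated by a superposition point. More generally, if $0\le q<P_1$ and $m(P_2,N_1+q)<1$, then $(R_1(q),R_2(q))$ maximizes $R_1$ over $\mathcal C$ given $R_2=R_2(q)$.
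\end{Thm}

\emph{Remark 1:} Condition (\ref{eq:thr}) is a lower bound on the SINR at receiver 2, and it always holds when the SINR is at least $x_0$. When the argument of $\ell$ is $1$, $10$ or $100$, the threshold is about $2.2$, $0.56$ or $0.095$, respectively.

\section{Overview of the Converse Argument}\label{sec:over}
Fano's inequality and the maximum-entropy bound give, up to vanishing terms,
\[
nR_2\le h(Y_2)-h(W),\qquad n(R_1+R_2)\le nC-[h(W)-h(A)].
\]
The task is thus to trade the \emph{gain} $h(Y_2)-h(W)$ against the \emph{cost} $h(W)-h(A)$. The optimal inputs are active on only a fraction $\theta^*$ of the coordinates. A tight bound must therefore count active directions rather than all $n$, and for a general code those directions can vary from point to point. We proceed in three steps.

\begin{enumerate}
\item We retain only the relation $W\cx Y_2$, which holds once $X_2$ is centered. We shrink the larger vector toward its mean. Whenever the convex order becomes tight, we condition on the faces of the tight convex function and continue within each face. This splits $W$ into orthogonal components, each with its own expansion factor. The gain, the power and the Fisher information then compare with sums of scalar Gaussian terms.
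\item We bound the gain by a relative entropy projection $\Psi$. Its derivative along the heat flow is controlled by a quadratic form, to which the first step applies.
\item We add the noise $Z_2$ gradually. The Lagrange multipliers are adjusted so that the active and the silent Gaussian inputs remain tied throughout.
\end{enumerate}

The first step is a form of localization \cite{LS,Kl}. Faces of tight convex functions are familiar from martingale transport \cite{DT,OS,GLS}, and our shrinking step uses the projection theorem of Gozlan and Juillet \cite{GJ}; see also \cite{ACJ}. Restricting a converse to directions selected by an optimal multiplier is also the idea of \emph{distortion projection} \cite{RW}, where the directions form a fixed subspace.

\section{Entropy and the Convex Order}\label{sec:cx}
Call $(W,Y)$ a \emph{regular pair} if $W\cx Y$ and both vectors have densities and finite entropies. A finite convex function $\varphi$ is \emph{tight} for the pair if $E\varphi(W)=E\varphi(Y)<\infty$. The goal of this section is the following comparison with scalar Gaussians.

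\begin{Thm}\label{thm:dec}
Let $(W,Y)$ be a regular pair in $\R^n$, and let $\varphi$ be tight for it. Suppose that $W$ has density $e^{-V}$ with $V\in\mathcal U_{1/\Lambda}$ smooth, and put $S=\nabla V(W)$. For every $\epsilon_0>0$ there are finitely many mutually orthogonal random vectors $D_j$, real numbers $y_j$, and numbers $0\le\tau_1\le\tau_2\le\cdots$ such that
\begin{enumerate}
\item[(a)] $E[D_j|\nabla\varphi(W)]=0$, $\ \sum_jD_j=W-E[W|\nabla\varphi(W)]$, and $\ip S{D_j}=y_j\|D_j\|^2$,
\item[(b)] $h(Y)-h(W)\le\sum_j\tau_jy_j\|D_j\|^2+\epsilon_0$,
\item[(c)] $v(W,Y)\ge\sum_j(e^{2\tau_j}-1)\|D_j\|^2$, and
\item[(d)] $\sum_{j\ge i}(y_j-\Lambda)\|D_j\|^2\le0$ for every $i$.
\end{enumerate}
\end{Thm}

For independent Gaussian coordinates, $y_j$ is the inverse variance of a coordinate of $W$, and $e^{\tau_j}$ is the factor by which $Y$ expands it.

The proof uses three lemmas. The first concerns the conditional measures on the faces of a convex function, whose absolute continuity is due to Caravenna and Daneri \cite{CD}. We need their log-concavity.

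\begin{Lem}\label{lem:faces}
Let $\varphi:\R^d\to\R$ be convex. Lebesgue measure can be written as $\int\omega_z\,\pi(dz)$, where $\pi$ is a probability measure and $\omega_z$ is concentrated on $\{\nabla\varphi=z\}$. For $\pi$-almost every $z$, the measure $\omega_z$ has a density $e^{-\Phi_z}$ on an affine subspace $E_z$, with $\Phi_z:E_z\to(-\infty,\infty]$ convex.
\end{Lem}
\begin{proof}
Given in Appendix A.
\end{proof}

Conditional entropies below are taken with respect to Lebesgue measure on $E_z$, and they are zero if $E_z$ is a point. Fix $\lambda\in(0,1/2]$. A function $\eta$ of $W$ is an \emph{$e$-field} for the pair $(W,Y)$ if
\begin{equation}\label{eq:field}
W+\eta\cx Y\qquad\text{and}\qquad h(W+\lambda\eta)-h(W)\ge\lambda\,[h(Y)-h(W)-e].
\end{equation}

\begin{Lem}\label{lem:glue}
Let $\varphi$ be tight for a regular pair $(W,Y)$. Then $\nabla\varphi(W)$ and $\nabla\varphi(Y)$ have the same law. For almost every value $z$, the conditional laws of $W$ and $Y$ form a regular pair in $E_z$. If $\eta$ is an $e$-field for almost every conditional pair, then it is an $e$-field for $(W,Y)$. In that case $\nabla\varphi(W+\lambda\eta)=\nabla\varphi(W)$, and $(W+\lambda\eta,Y)$ is a regular pair for which $\varphi$ is tight.
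\end{Lem}
\begin{proof}
Given in Appendix B.
\end{proof}

\begin{Lem}\label{lem:step}
Let $(W,Y)$ be a centered regular pair in $\R^d$, and let $0<u\le1$. There are a convex function $\varphi$ with $1$-Lipschitz gradient and a regular pair $(W,Y')$ for which $\varphi$ is tight, with the following properties. Put $K=\nabla\varphi(W)$, $D=E[W|K]$ and $F=(1-u)D-K$.
\begin{enumerate}
\item[(a)] $Y'-\nabla\varphi(Y')$ has the law of $uY$.
\item[(b)] If $(W',Y')$ is any regular pair for which $\varphi$ is tight, then $h(Y)-h(Y')\le d\log(1/u)-E\Delta\varphi(W')$.
\item[(c)] $EF=0$, $\ \|F\|\le(1-u)\|D\|$, and $u^2v(W,Y)\ge v(W,Y')+(1-u^2)\|W-D\|^2$.
\end{enumerate}
The laws of $(W,K)$ and $(Y',\nabla\varphi(Y'))$ can be chosen to depend measurably on the laws of $W$ and $Y$.
\end{Lem}
\begin{proof}
Given in Appendix C.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dec}]
Fix $0<\epsilon<1/2$, and put $u=1-\epsilon$ and $\lambda=\epsilon^2$. By induction on $M$, we construct a $2Md\epsilon^2$-field for every regular pair in dimension $d$. The construction depends measurably on the pair, so fields on different faces can be glued together.

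For $M=0$, let $W+\eta$ be the image of $W$ under the optimal transport map to $Y$. Then (\ref{eq:field}) with $e=0$ is the displacement concavity of entropy \cite{Mc}. Comparison with a martingale coupling gives $\|\eta\|^2\le v(W,Y)$.

For $M\ge1$, center the pair and apply Lemma \ref{lem:step}. Denote the resulting convex function by $\varphi_1$. The induction hypothesis on the faces of $\varphi_1$, together with Lemma \ref{lem:glue}, gives a $2(M-1)d\epsilon^2$-field $\eta'$ for $(W,Y')$. Define
\begin{equation}\label{eq:rec}
\eta=\frac{\eta'+\epsilon W-K}{1-\lambda\epsilon}.
\end{equation}
Then
\[
W+\eta=\frac{u}{1-\lambda\epsilon}\cdot\frac{W+\eta'-K}{u}+\frac{\epsilon(1-\lambda)}{1-\lambda\epsilon}\cdot W ,
\]
and the two weights sum to one. We have $W+\eta'\cx Y'$ on each face, and $K$ is constant there. Lemma \ref{lem:step}(a) therefore gives $(W+\eta'-K)/u\cx Y$. Since also $W\cx Y$, it follows that $W+\eta\cx Y$.

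Next let $W'=W+\lambda\eta'$. Since $\nabla\varphi_1(W')=K$,
\[
W+\lambda\eta=\frac{W'-\lambda\nabla\varphi_1(W')}{1-\lambda\epsilon}.
\]
This is a bi-Lipschitz image of $W'$, so
\begin{align}
h(W+\lambda\eta)-h(W')&=-d\log(1-\lambda\epsilon)+E\log\det\bigl(I-\lambda\nabla^2\varphi_1(W')\bigr)\nonumber\\
&\ge\lambda\,[d\epsilon-E\Delta\varphi_1(W')-d\lambda]\label{eq:s1}\\
&\ge\lambda\,[h(Y)-h(Y')-2d\epsilon^2],\label{eq:s2}
\end{align}
where
\begin{enumerate}
\item[(\ref{eq:s1})] uses $-t-t^2\le\log(1-t)\le-t$ for $0\le t\le1/2$, and
\item[(\ref{eq:s2})] uses Lemma \ref{lem:step}(b) and $\log(1/u)\le\epsilon+\epsilon^2$.
\end{enumerate}
Adding the inequality (\ref{eq:field}) for $\eta'$ completes the induction.

Now apply this construction, with $M=\lceil\epsilon^{-3/2}\rceil$, on each face of the function $\varphi$ in the theorem. Lemma \ref{lem:glue} gives a $2Mn\epsilon^2$-field $\eta$ for $(W,Y)$. By Gibbs' inequality and the semiconcavity of $V$,
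\[
h(W+\lambda\eta)\le EV(W+\lambda\eta)\le h(W)+\lambda\ip S\eta+\tfrac12\Lambda\lambda^2\|\eta\|^2 .
\]
Here $\|S\|<\infty$ by (\ref{eq:apriori}) in Appendix D, and $\|\eta\|\le2\|Y\|$. Hence, as $\epsilon\to0$,
\begin{equation}\label{eq:Seta}
h(Y)-h(W)\le\ip S\eta+o(1).
\end{equation}

It remains to identify $\eta$. Let $K_0=\nabla\varphi(W)$, and let $K_1,\dots,K_M$ be the vectors produced by the successive steps. Put
\[
\xi_j=W-E[W|K_0,\dots,K_j],\qquad\xi_{M+1}=0,\qquad D_j=\xi_{j-1}-\xi_j,\qquad\tau_j=(j-1)\epsilon .
\]
The vectors $D_1,\dots,D_{M+1}$ are martingale differences. We discard those that vanish and define $y_j$ by (a), so (a) holds.

Let $v_j$ be the average of $v$ over the conditional pairs after $j$ steps, so that $v_0=v(W,Y)$. Lemma \ref{lem:step}(c) gives $u^2v_{j-1}\ge v_j+(1-u^2)\|\xi_j\|^2$. Iterating, and using $\|\xi_j\|^2=\sum_{i>j}\|D_i\|^2$, we obtain
\begin{equation}\label{eq:power}
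v_0\ge\sum_{j=1}^{M+1}\bigl(u^{-2(j-1)}-1\bigr)\|D_j\|^2+u^{-2M}v_M .
\end{equation}
This proves (c), because $1/u\ge e^\epsilon$.

Let $F_j=\epsilon D_j-K_j$ and $w=(1-\epsilon^3)^{-1}$. Unrolling (\ref{eq:rec}) gives
\[
\eta=\sum_{j=1}^Mw^j(\epsilon\xi_j+F_j)+w^M\eta_M ,
\]
where $\eta_M$ is the field from the base case. We bound the three error terms.
\begin{itemize}
\item By (\ref{eq:power}), $\|\eta_M\|^2\le v_M\le u^{2M}v_0$, which tends to zero.
\item The $F_j$ are martingale differences with $\|F_j\|\le\epsilon\|D_j\|$. Their total contribution has norm $O(\epsilon)$.
\item Replacing $w^j$ by $1$ in the terms $\epsilon\xi_j$ changes $\eta$ by at most $(w^M-1)M\epsilon\|\xi_0\|=O(\epsilon)$.
\end{itemize}
Since $\epsilon\sum_{j=1}^M\xi_j=\sum_j\tau_jD_j$, we conclude that $\|\eta-\sum_j\tau_jD_j\|\to0$. With (\ref{eq:Seta}), this proves (b) for small $\epsilon$.

Finally, $\xi_{i-1}=\sum_{j\ge i}D_j$ is orthogonal to every function of $W-\xi_{i-1}$. Therefore
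\[
\ip S{\xi_{i-1}}=\ip{\nabla V(W)-\nabla V(W-\xi_{i-1})}{\xi_{i-1}}\le\Lambda\|\xi_{i-1}\|^2 ,
\]
which is (d).
\end{proof}

\section{Converse Ingredients}\label{sec:ingr}
This section treats the parameters at which the active and the silent Gaussian inputs are tied. For $L>0$ define
\[
\Psi(W,L)=\inf_{U\in\mathcal U_L}EU(W)-h(W).
\]
We may assume that $X_2$ is centered. For every $U\in\mathcal U_L$, independence and semiconcavity give $h(Y_2)\le EU(W+X_2)\le EU(W)+\|X_2\|^2/2L$. Hence
\begin{equation}\label{eq:relax}
h(Y_2)-h(W)\le\Psi(W,L)+\frac{\|X_2\|^2}{2L}.
\end{equation}

\begin{Thm}\label{thm:tie}
Let $p>0$ and $a\ge N_1$. Suppose that $m(p,a)=1$, or that $m(p,a)>1$ and $a=N_1$. Put $L=a+N_2+p$ and $\beta=c(a)/\psi\bigl((a+N_2)/L\bigr)$. Then
\[
\beta\,\Psi(W,L)\le h(W)-h(A).
\]
\end{Thm}

The three subsections below prove this theorem. Throughout, $A_s=A+\sqrt s\,G$, and $A_s$ has density $e^{-V_s}$ with $V_s\in\mathcal U_{N_1+s}$.

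\subsection{The Projection}
\begin{Lem}\label{lem:proj}
The function $(s,L)\mapsto\Psi(A_s,L)$ is lower semicontinuous and locally bounded, and the infimum is attained. Let $U$ attain it, and let $Y$ have density $e^{-U}$.
\begin{enumerate}
\item[(a)] The pair $(A_s,Y)$ is regular, the function $\varphi=|x|^2/2L-U$ is tight for it, and
\[
\Psi(A_s,L)=h(Y)-h(A_s)-\frac{v(A_s,Y)}{2L}.
\]
\item[(b)] Let $S=\nabla V_s(A_s)$ and $B=\nabla U(A_s)$. If $L(\cdot)$ is increasing and $C^1$ to the right of $s$, with $L(s)=L$ and right derivative $L'$ at $s$, then
\[
\limsup_{t\downarrow0}\frac{\Psi(A_{s+t},L(s+t))-\Psi(A_s,L)}t\le-\tfrac12\ip{S-B}{S-L'B}.
\]
\end{enumerate}
\end{Lem}
\begin{proof}
Given in Appendix D.
\end{proof}

\subsection{The Gaussian Path}
We next choose multipliers for each intermediate noise variance $s\in(0,N_2]$. Let $p_c(s)$ be the solution of $\kappa\bigl(p_c/(a+s)\bigr)=\ell(s/a)$, and put
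\[
L(s)=a+s+\min\{p_c(s),p\},\qquad\beta(s)=\frac{\frac12\log(1+s/a)}{\psi\bigl((a+s)/L(s)\bigr)} .
\]
The hypothesis of Theorem \ref{thm:tie} implies $p\le p_c(N_2)$, so $L(N_2)=L$ and $\beta(N_2)=\beta$. As $s\downarrow0$, $L(s)$ has a finite limit greater than $a$, and $\beta(s)\to0$. Primes denote right derivatives. Define the quadratic form
\[
Q_s(y,z)=\tfrac12|y|^2+\tfrac12\beta(s)\,(y-z)\cdot\bigl(y-L'(s)z\bigr).
\]

\begin{Lem}\label{lem:path}
The functions $L(\cdot)$ and $\beta(\cdot)$ are continuous and piecewise smooth, with $L'\ge1$ and $\beta'\ge0$. For $0<s<N_2$, the form $Q_s$ is positive semidefinite, and
\begin{equation}\label{eq:scalar}
\beta'(s)\Bigl[\tau y-\frac{e^{2\tau}-1}{2L(s)}\Bigr]\le Q_s\Bigl(y,\frac1{L(s)}\Bigr)\qquad\text{for all }\tau\ge0\text{ and }y\le\frac1{N_1+s}.
\end{equation}
\end{Lem}
\begin{proof}
Given in Appendix E.
\end{proof}

\subsection{Integration along the Heat Flow}
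Let
\[
\Pi(s)=\beta(s)\Psi(A_s,L(s))-[h(A_s)-h(A)].
\]
Theorem \ref{thm:tie} asserts that $\Pi(N_2)\le0$. The function $\Pi$ is lower semicontinuous, and $\Pi(s)\to0$ as $s\downarrow0$. It therefore suffices to show that its upper right derivative is nonpositive on $(0,N_2)$.

Fix $s$, and take $Y,\varphi,S,B$ from Lemma \ref{lem:proj} with level $L(s)$. Write $\mu=1/L(s)$, $\Lambda=1/(N_1+s)$ and $\Psi=\Psi(A_s,L(s))$. De Bruijn's identity gives $\frac d{ds}h(A_s)=\frac12\|S\|^2$. By Lemma \ref{lem:proj}(b), the upper right derivative of $\Pi$ is thus at most $\beta'\Psi-EQ_s(S,B)$. We must prove that
\begin{equation}\label{eq:goal}
\beta'\Psi\le EQ_s(S,B).
\end{equation}

Apply Theorem \ref{thm:dec} to $(A_s,Y)$ and $\varphi$. Since $B=\mu A_s-\nabla\varphi(A_s)$, part (a) shows that the projections of $S$ and $B$ onto the span of the $D_j$ are $\sum_jy_jD_j$ and $\mu\sum_jD_j$. Because $Q_s$ is positive semidefinite,
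\begin{equation}\label{eq:bessel}
EQ_s(S,B)\ge\sum_jQ_s(y_j,\mu)\|D_j\|^2 .
\end{equation}

Inequality (\ref{eq:scalar}) covers only $y\le\Lambda$, so we extend it. Let $\sigma(\tau)=\bigl(\beta'\tau-\partial_yQ_s(\Lambda,\mu)\bigr)^+$, which is nonnegative and nondecreasing in $\tau$. The function $y\mapsto\beta'\tau y-Q_s(y,\mu)$ is strictly concave. If $\sigma(\tau)=0$, its maximum is attained at some $y\le\Lambda$. Otherwise it lies below its tangent at $\Lambda$, whose slope is $\sigma(\tau)$. In both cases (\ref{eq:scalar}) yields
\begin{equation}\label{eq:ext}
\beta'\Bigl[\tau y-\frac\mu2(e^{2\tau}-1)\Bigr]\le Q_s(y,\mu)+\sigma(\tau)(y-\Lambda)\qquad\text{for all real }y .
\end{equation}
Consequently
\begin{align}
\beta'(\Psi-\epsilon_0)&\le\sum_j\beta'\Bigl[\tau_jy_j-\frac\mu2(e^{2\tau_j}-1)\Bigr]\|D_j\|^2\label{eq:f1}\\
&\le\sum_jQ_s(y_j,\mu)\|D_j\|^2+\sum_j\sigma(\tau_j)(y_j-\Lambda)\|D_j\|^2\label{eq:f2}\\
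&\le EQ_s(S,B),\label{eq:f3}
\end{align}
where
\begin{enumerate}
\item[(\ref{eq:f1})] combines Lemma \ref{lem:proj}(a) with parts (b) and (c) of Theorem \ref{thm:dec},
\item[(\ref{eq:f2})] is (\ref{eq:ext}), and
\item[(\ref{eq:f3})] uses (\ref{eq:bessel}), and the last sum is nonpositive by part (d) and summation by parts.
\end{enumerate}
Letting $\epsilon_0\to0$ gives (\ref{eq:goal}), and Theorem \ref{thm:tie} follows.

\section{Proof of Theorem \ref{thm:ineq}}\label{sec:thm1}
Write $(\theta,p,a)$ for $(\theta^*,p^*,a^*)$. Put $k=a+N_2$, $x=p/k$ and $L=k+p$, and note that $r(p,a)=\psi(k/L)+p/2L$. By the definition of $\theta^*$, either $(p,a)$ satisfies the hypothesis of Theorem \ref{thm:tie}, or $m(p,a)<1$ and $\theta=1$.

\emph{Case 1: the hypothesis of Theorem \ref{thm:tie} holds.} That theorem and (\ref{eq:relax}) give
\[
\frac{h(Y_2)-h(W)}n\le\frac c\beta+\frac P{2L}=\theta\Bigl[\psi(k/L)+\frac p{2L}\Bigr]=\Gamma(P,c).
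\]

In the remaining cases $P=p$, $c=c(a)$ and $\kappa(x)>\ell(N_2/a)$. By Costa's entropy power inequality \cite{CostaEPI}, $s\mapsto e^{2h(A_s)/n}$ is concave. Its value at $0$ is at least $a/k$ times its value at $N_2$. Hence
\begin{equation}\label{eq:costa}
h(W)-h(A_{N_2-t})\le\frac n2\log\frac k{k-t}\qquad\text{for }0<t\le N_2 .
\end{equation}

\emph{Case 2: $\kappa(x)<1$.} Choose $t\in(0,N_2)$ with $\ell(t/(k-t))=\kappa(x)$. Consider the channel with noise variances $N_1+N_2-t$ and $t$, which has the same $W$ and $Y_2$. For this channel, the pair $(p,k-t)$ has $m=1$. By (\ref{eq:costa}), Case 1 applies with $\theta=1$ and gives $h(Y_2)-h(W)\le\frac n2\log(1+x)$.

\emph{Case 3: $\kappa(x)\ge1$.} Let $S$ be the gradient of the potential of $W$, evaluated at $W$. Dividing (\ref{eq:costa}) by $t$ and letting $t\to0$ gives $\|S\|^2\le n/k$. Put
\[
\alpha=\frac x{2(1+x)},\qquad\tau_0=\tfrac12\log(1+x)-2\alpha .
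\]
The condition $\kappa(x)\ge1$ says that $\tau_0\ge0$. We claim that
\begin{equation}\label{eq:high}
\tau y\le\alpha ky^2+\frac\alpha p\bigl(e^{2(\tau+\tau_0)}-1\bigr)\qquad\text{for all }\tau\ge0\text{ and real }y .
\end{equation}
After maximizing over $y$, the claim becomes $b^2\le2\alpha(e^{2b}-1-2b)$ for $b=\tau-2\alpha\ge-2\alpha$. The ratio $(e^{2b}-1-2b)/b^2$ is increasing, so it suffices to check $\tau=0$. There (\ref{eq:high}) holds because $\tau_0\ge0$.

Center $W$ and $Y_2$, and apply Lemma \ref{lem:step} to them with $u=e^{-\tau_0}$. Then apply Theorem \ref{thm:dec} to the resulting pair $(W,Y')$ and function $\varphi$. Parts (b) and (c) of these two results give
\[
h(Y_2)-h(W)\le n\tau_0+\sum_j\tau_jy_j\|D_j\|^2+\epsilon_0,\qquad np\ge\sum_j\bigl(e^{2(\tau_j+\tau_0)}-1\bigr)\|D_j\|^2 .
\]
Bessel's inequality gives $\sum_jy_j^2\|D_j\|^2\le\|S\|^2\le n/k$. By (\ref{eq:high}),
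\[
h(Y_2)-h(W)\le n(\tau_0+2\alpha)+\epsilon_0=\frac n2\log(1+x)+\epsilon_0 .
\]
Since $\epsilon_0$ is arbitrary, the proof of Theorem \ref{thm:ineq} is complete.

\section{Converse Proof of Theorems \ref{thm:gap} and \ref{thm:exact}}\label{sec:cap}
\begin{Lem}\label{lem:outer}
Let $(R_1,R_2)\in\mathcal C$ and $0<c\le c(N_1)$. If $R_2>\Gamma(P_2,c)$, then $R_1+R_2\le C-c$.
\end{Lem}
\begin{proof}
It suffices to consider achievable pairs. Let $X_1,X_2$ be the codewords. Fano's inequality gives
\[
nR_1\le h(A)-h(Z_1)+o(n),\qquad nR_2\le h(Y_2)-h(W)+o(n).
\]
By Theorem \ref{thm:ineq}, the second inequality forces $h(W)-h(A)>nc$ for large $n$. Now add the two inequalities. The codewords are independent, so $Y_2$ has total variance at most $nT_1$, and $h(Y_2)-h(Z_1)\le nC$.
\end{proof}

The single-user bounds are $R_1\le\frac12\log(1+P_1/N_1)=R_1(P_1)$ and $R_2\le R_2(0)$. A pair in $\mathcal C$ with $R_2\le R_2(P_1)$ is therefore dominated by Sato's corner. In the next two proofs we may thus assume that $R_2=R_2(q)$ for some $0\le q<P_1$.

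\begin{proof}[Proof of Theorem \ref{thm:exact}]
The function $m(P_2,\cdot)$ is continuous and increasing. Under either hypothesis, $m(P_2,N_1+q')\le1$ for all $q'$ slightly larger than $q$. For such $q'$ we have $\theta^*=1$ and
\[
\Gamma\bigl(P_2,c(N_1+q')\bigr)=R_2(q')<R_2 .
\]
Lemma \ref{lem:outer} gives $R_1+R_2\le C-c(N_1+q')$. Letting $q'\downarrow q$ yields $R_1\le R_1(q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap} and Corollary \ref{cor:high}]
Let $c^*=c^*(R_2)$. Every $c<c^*$ has $\Gamma(P_2,c)<R_2$, so Lemma \ref{lem:outer} gives
\begin{equation}\label{eq:sum}
R_1+R_2\le C-c^*.
\end{equation}
Let $(\theta,p,a)$ be the triple that defines $\Gamma(P_2,c^*)$, and put $k=a+N_2$.

Suppose first that $k+p\le T_\theta$. Lemma \ref{lem:ach} achieves the same $R_2$ with sum rate $C-c^*-\frac12\log(T_1/T_\theta)$. The loss is at most $\frac12\log(1+N_2/T_0)\le\gamma$. The triple does not depend on $P_1$, so for any fixed $R_2$ this case applies once $P_1$ is large. Since (\ref{eq:sum}) holds for every $R_2>0$ and $C-\frac12\log(1+P_1/N_1)\to0$, the corollary follows.

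Suppose next that $k+p>T_\theta$. If $\theta=1$, then $a>N_1+P_1$ and $R_2<R_2(P_1)$, which was excluded. Thus $\theta<1$, so $m(p,a)\ge1$ and $p/k<x_0<4$. It follows that $k>T_0/5$. By concavity of the logarithm, $R_2=\theta r(p,a)\le r(P_2,a)$, and hence $N_1+q\ge a$. The superposition point with parameter $q$ then has sum rate
\[
C-c(N_1+q)\ge C+\tfrac12\log(1-N_2/k)\ge C-\gamma .
\]
Comparison with (\ref{eq:sum}) finishes the proof.
\end{proof}

\emph{Remark 2:} Theorem \ref{thm:ineq} is sharp for all parameters, but Lemma \ref{lem:outer} also bounds $h(Y_2)$ by the entropy of a white Gaussian vector. When $\theta<1$, the scheme of Lemma \ref{lem:ach} produces different output variances in its two phases, so it does not meet this bound. We have not removed the resulting gap at finite $P_1$.

\section*{Appendix A:\quad Proof of Lemma \ref{lem:faces}}
Let $\pi$ be the law of $\nabla\varphi(G)$. Let $\omega_z$ be the conditional law of $G$ given $\nabla\varphi(G)=z$, divided by the Gaussian density. These Radon measures disintegrate Lebesgue measure. By Borell's theorem \cite{Bor}, a Radon measure has a log-concave density on the affine hull of its support if
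\begin{equation}\label{eq:BM}
\omega_z(H)\ge\omega_z(H_0)^{1-t}\,\omega_z(H_1)^t,\qquad H=(1-t)H_0+tH_1,
\end{equation}
for all compact $H_0,H_1$ and $0<t<1$. By approximation from outside, it suffices to treat rational $t$ and finite unions of rational boxes. This is a countable family, so we may fix $H_0,H_1,t$.

Suppose that (\ref{eq:BM}) fails on a set $J$ with $\pi(J)>0$. We may assume that $J$ is bounded and that $\log\omega_z(H_i)$ is bounded on $J$. Let $K\sim\pi(\cdot|J)$. Given $K=z$, let $X_i$ be distributed as $\omega_z$ normalized on $H_i$. Then $X_i$ has a density, $\nabla\varphi(X_i)=K$, and
\[
h(X_i)=\log\pi(J)+E\log\omega_K(H_i),\qquad i=0,1 .
\]

We couple $X_0$ and $X_1$ by a generalized geodesic, as in \cite[Ch.~9]{AGS}. Transport $K+\delta G$ optimally to each $X_i$. The convex combination of the two maps is the gradient of a convex function. The Monge--Amp\`ere equation \cite{Mc} and the concavity of $\log\det$ give
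\begin{equation}\label{eq:gg}
h\bigl((1-t)X_0+tX_1\bigr)\ge(1-t)h(X_0)+t\,h(X_1)
\end{equation}
for this coupling. Let $\delta\to0$ along a weakly convergent subsequence. Entropy is upper semicontinuous on a compact set, so (\ref{eq:gg}) persists. Each limiting coupling $(X_i,K)$ is optimal. Since $X_i$ has a density, the optimal coupling is unique, so $K=\nabla\varphi(X_i)$ in the limit.

The set $\{x:z\in\partial\varphi(x)\}$ is convex. Hence $X=(1-t)X_0+tX_1$ satisfies $K\in\partial\varphi(X)$. By (\ref{eq:gg}), $X$ has a density, so $K=\nabla\varphi(X)$. Also $X\in H$. Apply Gibbs' inequality with the test density equal to $1/(\pi(J)\,\omega_{\nabla\varphi(x)}(H))$ on $H\cap\{\nabla\varphi\in J\}$. This gives $h(X)\le\log\pi(J)+E\log\omega_K(H)$, which contradicts (\ref{eq:gg}) and the choice of $J$.

\section*{Appendix B:\quad Proof of Lemma \ref{lem:glue}}
Take a martingale coupling. The nonnegative variable $\varphi(Y)-\varphi(W)-\nabla\varphi(W)\cdot(Y-W)$ has mean zero, so it vanishes. Thus $\nabla\varphi(W)\in\partial\varphi(Y)$. Since $Y$ has a density, $\nabla\varphi(Y)=\nabla\varphi(W)$, and we call this vector $K$. The coupling remains a martingale given $K$.

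Let $X$ have a density $f$, and suppose that $\nabla\varphi(X)$ has the law of $K$. Write $\nu(z)$ for the density of that law with respect to $\pi$. Given $\nabla\varphi(X)=z$, the vector $X$ has density $fe^{-\Phi_z}/\nu(z)$ on $E_z$. With a subscript $z$ denoting conditioning,
\begin{equation}\label{eq:cond}
E_z[-\log f(X)]=h_z(X)-E_z\Phi_z(X)-\log\nu(z).
\end{equation}
Finite second moments give $h_z(X)<\infty$ and $E_z\Phi_z(X)>-\infty$. If $h(X)$ is finite, both terms are therefore finite for almost every $z$. So the conditional pairs are regular.

Let $W'=W+\lambda\eta=(1-\lambda)W+\lambda(W+\eta)$. Conditionally on $K=z$ we have $W'\cx Y$, and convexity of $\Phi_z$ gives
\[
E_z\Phi_z(W')-E_z\Phi_z(W)\le\lambda\,[E_z\Phi_z(Y)-E_z\Phi_z(W)]<\infty .
\]
By (\ref{eq:field}), the conditional law of $W'$ has a density on $E_z$. By the last display, it is absolutely continuous with respect to $\omega_z$. Hence $W'$ has a density and $\nabla\varphi(W')=K$.

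Subtract the last display from the conditional form of (\ref{eq:field}), use (\ref{eq:cond}) for $W$, $W'$ and $Y$, and average over $z$. The terms $\log\nu(z)$ cancel, and we obtain the unconditional entropy inequality. The convex orders also survive averaging. Finally, $\varphi$ is affine on the support of $\omega_z$, and the conditional means of $W'$ and $Y$ agree. So $\varphi$ is tight for $(W',Y)$.

\section*{Appendix C:\quad Proof of Lemma \ref{lem:step}}
We use the following result \cite[Proposition 1.1 and Theorem 1.2]{GJ}. Among laws dominated by that of $uY$ in convex order, exactly one is closest to the law of $W$ in quadratic Wasserstein distance. Moreover, there is a lower semicontinuous convex $f$, with $f(uY)$ integrable, that has the following property. If
\[
\varphi(x)=\min_y\{f(y)+\tfrac12|x-y|^2\},\qquad K=\nabla\varphi(W),\qquad\bar W=W-K,
\]
then $\bar W$ has the closest law, and $\frac12\|K\|^2=E\varphi(W)-Ef(uY)$.

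The function $\varphi$ is convex with $1$-Lipschitz gradient. The minimum is attained at $y=x-\nabla\varphi(x)$, which is characterized by $x-y\in\partial f(y)$. Thus $K\in\partial f(\bar W)$ and $Ef(\bar W)=Ef(uY)$.

Let $\bar Y$ have the law of $uY$, with $E[\bar Y|W]=\bar W$. As in Appendix B, $K\in\partial f(\bar Y)$. Since $\bar Y$ has a density, $K=\nabla f(\bar Y)$. Put $Y'=\bar Y+K$. Then $\nabla\varphi(Y')=K$, $E[Y'|W]=W$, and $E\varphi(Y')=Ef(\bar Y)+\frac12\|K\|^2=E\varphi(W)$. This proves tightness and (a).

The couplings $(W,\bar W)$ and $(\bar Y,K)$ are the unique optimal couplings of their marginals. The closest law is unique as well. Unique minimizers of these lower semicontinuous problems depend measurably on the data, which gives the last assertion of the lemma.

For (b), the Lipschitz map $x\mapsto x-\nabla\varphi(x)$ sends $Y'$ to $\bar Y$, and it is injective on a set of full probability. Hence $Y'$ has a density, and the area formula gives
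\[
h(Y)+d\log u=h(Y')+E\log\det\bigl(I-\nabla^2\varphi(Y')\bigr)\le h(Y')-E\Delta\varphi(Y').
\]
In particular $h(Y')$ is finite. Now let $(W',Y')$ be as in (b). The function $\varphi_t(x)=E\varphi(x+\sqrt t\,G)$ is convex and $\varphi$ is tight, so
\[
E(\varphi_t-\varphi)(W')\le E(\varphi_t-\varphi)(Y').
\]
As $t\downarrow0$, the quotient $(\varphi_t-\varphi)/t$ converges boundedly to $\Delta\varphi/2$ almost everywhere. Hence $E\Delta\varphi(W')\le E\Delta\varphi(Y')$, and (b) follows.

For (c), the vectors $W$ and $\bar W$ are centered, so $EF=0$. Since $uW\cx uY$,
\[
Ef(\bar W)=Ef(uY)\ge Ef(uW)\ge Ef(\bar W)+\ip K{uW-\bar W}.
\]
This says that $\ip KF\ge0$, that is, $\|F\|^2\le(1-u)\ip DF$. Hence $\|F\|\le(1-u)\|D\|$ and $\|uD+F\|^2\ge u^2\|D\|^2$. From $\bar W=(W-D)+(uD+F)$ we get
\[
\|\bar W\|^2\ge u^2\|W\|^2+(1-u^2)\|W-D\|^2 .
\]
Finally, $v(W,Y')=\|\bar Y-\bar W\|^2=u^2\|Y\|^2-\|\bar W\|^2$, which proves (c).

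\section*{Appendix D:\quad Proof of Lemma \ref{lem:proj}}
Let $U\in\mathcal U_L$. Integrating the bound $U(y)\le U(x)+\nabla U(x)\cdot(y-x)+|y-x|^2/2L$ after exponentiation gives
\begin{equation}\label{eq:apriori}
|\nabla U(x)|^2\le\frac2L\Bigl[U(x)-\frac n2\log(2\pi L)\Bigr]\quad\text{almost everywhere}.
\end{equation}
The square root of the bracket is therefore Lipschitz. So $U$ is bounded below, $U=O(1+|x|^2)$ and $\nabla U=O(1+|x|)$, with constants depending only on $n$, $L$ and $U(0)$.

Let $(s_i,L_i)\to(s,L)$ and $U_i\in\mathcal U_{L_i}$, with $EU_i(A_{s_i})$ bounded. Then $U_i(0)$ is bounded. A subsequence converges locally uniformly to some $U$, and $EU_i(A_{s_i})\to EU(A_s)$. Fatou's lemma gives $\int e^{-U}\le1$, so normalizing $U$ can only lower it. This proves attainment and lower semicontinuity. Local boundedness follows from $\Psi\ge0$ and from testing a quadratic $U$.

\emph{Proof of (a).} Let $\chi$ be convex and either Lipschitz or equal to $|x|^2/4L$. The function
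\[
\zeta(t)=\log Ee^{t(\chi-\varphi)(Y)}
\]
is convex and finite on $[0,1]$, and $U-t(\chi-\varphi)+\zeta(t)\in\mathcal U_L$. Optimality of $U$ gives $\zeta(t)\ge tE(\chi-\varphi)(A_s)$. Dividing by $t$ and letting $t\downarrow0$,
\[
\zeta(1)\ge E(\chi-\varphi)(Y)\ge E(\chi-\varphi)(A_s).
\]
Taking $\chi=0$ shows that $E\varphi(Y)\le E\varphi(A_s)$. Taking $\chi=|x|^2/4L$ then shows that $\|Y\|<\infty$. Large multiples of a Lipschitz $\chi$ give $E\chi(Y)\ge E\chi(A_s)$. Hence $A_s\cx Y$, and $\varphi$ is tight. Therefore $EU(A_s)=h(Y)-v(A_s,Y)/2L$, which is (a).

\emph{Proof of (b).} Put $b=L(s+t)-L$, and let $Y+\sqrt b\,G$ have density $e^{-U_t}$. Completing the square shows that $|x|^2/2(L+b)-U_t(x)$ equals, up to a constant,
\[
\log E\exp\varphi\Bigl(\frac{Lx}{L+b}+\sqrt{\frac{Lb}{L+b}}\,G\Bigr).
\]
This is convex in $x$, so $U_t\in\mathcal U_{L(s+t)}$. Thus $\Theta(t)=EU_t(A_{s+t})-h(A_{s+t})$ is an upper bound on $\Psi(A_{s+t},L(s+t))$, with equality at $t=0$.

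Let $S_t=\nabla V_{s+t}(A_{s+t})$ and $B_t=\nabla U_t(A_{s+t})$. For $t>0$ we have $\partial_tU_t=\frac12L'(s+t)(\Delta U_t-|\nabla U_t|^2)$, and integration by parts gives $E\Delta U_t(A_{s+t})=\ip{S_t}{B_t}$. Hence
\[
\Theta'(t)=\tfrac12\ip{S_t}{B_t}+\tfrac12L'(s+t)\ip{S_t-B_t}{B_t}-\tfrac12\|S_t\|^2=-\tfrac12\ip{S_t-B_t}{S_t-L'(s+t)B_t}.
\]
These operations are justified by (\ref{eq:apriori}) and by the bound $\nabla^2U_t=O(1+|x|^2)$, which holds locally uniformly in $t>0$. The latter follows from Jensen's inequality, which bounds $E[|Y-x|^2\mid Y+\sqrt b\,G=x]$ by a constant times $1+|U_t(x)|$.

As $t\downarrow0$, $U_t\to U$ locally uniformly, so $\nabla U_t\to\nabla U$ almost everywhere. The gradients have uniformly linear growth. The densities of $A_{s+t}$ converge pointwise, and their second moments converge. Hence $\Theta$ is continuous at $0$ and $\Theta'(t)\to-\frac12\ip{S-B}{S-L'B}$, which proves (b).

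\section*{Appendix E:\quad Proof of Lemma \ref{lem:path}}
For $p'>0$, put $\rho=s/a$, $x=p'/(a+s)$ and $m=\ell(\rho)/\kappa(x)$. We have $x\kappa'(x)=1-\ell(x)$ and $\ell'(\rho)=-\kappa(\rho)/(\rho(1+\rho))$. With $p'$ held fixed,
\begin{equation}\label{eq:m}
(1+\rho)\frac{\partial\log m}{\partial\rho}=\frac{1-\ell(x)}{\kappa(x)}-\frac{\kappa(\rho)}{\rho\,\ell(\rho)}\ge\frac1{1+\kappa(x)}-\frac1{1+\ell(\rho)} .
\end{equation}
Each of the two termwise bounds here is equivalent to the classical inequality $(1+y)\ell(y)^2\le1$. The right side of (\ref{eq:m}) is nonnegative whenever $m\ge1$. Since $m$ decreases in $p'$, the smooth function $p_c$ is nondecreasing.

The path therefore has two phases, either of which may be empty. In the first, $p'=p_c(s)$, $m=1$ and $L'\ge1$. In the second, $p'=p$, $m\ge1$ and $L'=1$, and $m$ is nondecreasing by (\ref{eq:m}). The second phase is needed only when $m(p,a)>1$, and then $a=N_1$.

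In both phases $\beta(s)=\rho(1+1/x)\,m$. In the first phase $x$ decreases with $s$, and in the second $x$ decreases and $m$ does not. So $\beta'\ge0$.

For $z>0$ define
\[
f(s,z)=\beta(s)\,\psi\Bigl(\frac{z+s}{L(s)}\Bigr)-\tfrac12\log\Bigl(1+\frac sz\Bigr).
\]
Direct differentiation gives
\[
f(s,a)=0,\qquad\partial_zf(s,a)=-\frac{s\,(m-1)}{2a(a+s)},\qquad\partial_sf(s,z)=-H(z+s),
\]
where, with $s$ fixed and $L=L(s)$,
\[
H(k)=k\,Q_s(1/k,1/L)-\beta'\psi(k/L).
\]
Let $k^*=a+s$. Differentiating the first two identities in $s$ gives $H(k^*)=0$ and $H'(k^*)\ge0$, with $H'(k^*)=0$ in the first phase. Also $H(L)=1/2L>0$. Finally, $k^2H'(k)$ is a polynomial of degree at most two that is negative at $k=0$.

Suppose that $H(k_1)<0$ for some $k_1\in(k^*,L)$. Then this polynomial is negative at $0$, nonnegative at $k^*$, negative somewhere in $(k^*,k_1)$, and positive somewhere in $(k_1,L)$. That is impossible. Suppose next, in the first phase, that $H(k_1)<0$ for some $k_1<k^*$. Then the polynomial is negative at $0$, positive somewhere in $(k_1,k^*)$, zero at $k^*$, and positive somewhere in $(k^*,L)$. That is impossible too. Hence
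\begin{equation}\label{eq:H}
\beta'\,y\,\psi\Bigl(\frac1{yL}\Bigr)\le Q_s(y,1/L)
\end{equation}
holds for all $y\ge1/L$ in the first phase, and for $1/L\le y\le1/(N_1+s)$ in the second.

We now check that $Q_s$ is positive semidefinite, for which scalar arguments suffice. The product $(y-z)(y-L'z)$ is nonnegative unless $1<y/z<L'$. That can occur only in the first phase. There we may scale to $z=1/L$ and $y>1/L$, and (\ref{eq:H}) gives $Q_s(y,z)\ge0$.

Finally, the supremum of $\tau y-(e^{2\tau}-1)/2L$ over $\tau\ge0$ is $y\,\psi(1/(yL))$ if $y\ge1/L$, and it is $0$ otherwise. So (\ref{eq:scalar}) follows from (\ref{eq:H}) and the nonnegativity of $Q_s$.

\end{document}
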